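# A Riemann–Hilbert embedding for holonomic q-difference modules in several variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $|q|\ne1$ and $E=\mathbb C^*/q^{\mathbb Z}$. To a holonomic $q$-difference module in $n$ variables we attach its complexes of holomorphic solutions with prescribed theta growth along the $2n$ divisors $x_i=0,\infty$. We prove that these complexes are coherent on $E^n$. They change only across finitely many walls, determined by rational Lagrangian subspaces. We then prove that the resulting functor is fully faithful on the bounded derived category. No assumption is made on slopes, singularities or resonances.

## 1. Introduction

Fix $q\in\mathbb C$ with $|q|>1$. Let $A=A_n$ be the quantum torus, generated by commuting variables $x_1^{\pm1},\dots,x_n^{\pm1}$ and commuting variables $y_1^{\pm1},\dots,y_n^{\pm1}$, with $y_ix_j=q^{\delta_{ij}}x_jy_i$. The case $|q|<1$ follows by inverting the $y_i$. The algebra acts on functions on $\mathbb T=(\mathbb C^*)^n$ by $(y^jf)(x)=f(q^jx)$ for $j\in\mathbb Z^n$.

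A finitely generated $A$-module is *holonomic* if its Gelfand–Kirillov (GK) dimension is at most $n$. Write $D^b_{\rm hol}(A)$ for the derived category of bounded complexes with holonomic cohomology. Let
$$\pi:\mathbb T\to X=\mathbb T/q^{\mathbb Z^n}=E^n$$
be the projection.

### The problem and previous results

Kontsevich and Soibelman proposed a Riemann–Hilbert correspondence for holonomic $A_n$-modules for every $n$. It is phrased in terms of Fukaya categories of rational Lagrangian cones and coherent sheaves on $E^n$ [So, Ko]. It is listed among the future parts of their program in [KS, §1.2].

The case $n=1$ is understood.

- Bézivin [Be] and Ramis [Ra] proved index and growth theorems. Roques and Sauloy [RS] computed Euler characteristics of solution sheaves.
- Sauloy [Sau] described the Stokes sheaf by vector bundles on $E$.
- The local correspondence is due to Ramis–Sauloy–Zhang [RSZ] and van der Put–Reversat [PR].
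- The global correspondence is due to Kontsevich–Soibelman; see [Mo, §§1.5, 10].

For $n\ge2$, the general results I know are algebraic. Sabbah [Sab] developed the theory of holonomic modules. Etingof [Et] proved that each of them becomes finite and free over $\mathbb C[x^{\pm1}]$ after a twist by $\mathrm{Sp}(2n,\mathbb Z)$. Such a module defines a vector bundle on $X$, but passing to this bundle is not a full functor, even for $n=1$. To my knowledge, neither of the two theorems below was known for any $n\geq2$.

### Results

Put $u(x)=(\log|x_i|/\log|q|)_i\in\mathbb R^n$. Define $\rho:\mathbb R^n\to\mathbb R^{2n}$ and, for $t=(t_i^\pm)\in\mathbb R^{2n}$, a weight $\varphi_t$ by
$$\rho_i^\pm(u)=\tfrac12\max(\pm u_i,0)^2,\qquad \varphi_t(u)=t\cdot\rho(u).$$
Order $\mathbb R^{2n}$ coordinatewise, and write $s\ll t$ if every inequality is strict. A real number $\lambda$ also denotes the vector $(\lambda,\dots,\lambda)$, so that $\varphi_\lambda(u)=\lambda|u|^2/2$.

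Let $\mathcal O_t\subset\pi_*\mathcal O_{\mathbb T}$ be the sheaf of functions that satisfy, locally on $X$, a bound
$$|f(x)|\le C|q|^{\varphi_{t-\varepsilon}(u(x))}\quad\text{for some }C,\varepsilon>0.$$
Jacobi's function $\theta(x_i)$ has size about $|q|^{u_i^2/2}$. Thus $t_i^+$ and $t_i^-$ measure growth in powers of $\theta(x_i)$ at $x_i=\infty$ and $x_i=0$. Put also $\mathcal O_{+\infty}=\pi_*\mathcal O_{\mathbb T}$ and $\mathcal O_{-\infty}=\pi_!\mathcal O_{\mathbb T}$.

All these sheaves carry commuting actions of $A$ and $\mathcal O_X$. Define
$$\operatorname{Sol}_t(M)=R\mathrm{Hom}_A(M,\mathcal O_t).$$
Let $\mathcal P(X)$ be the abelian category of functors from $(\mathbb R^{2n},\le)$ to $\mathcal O_X$-modules. Letting $t$ vary gives a triangulated functor
$$\operatorname{Sol}:D^b_{\rm hol}(A)^{\rm op}\longrightarrow D^b(\mathcal P(X)).$$

**Theorem A (constructibility).** Let $M\in D^b_{\rm hol}(A)$.

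1. For every $t\in\mathbb R^{2n}$, the cohomology sheaves of $\operatorname{Sol}_t(M)$ are coherent. Moreover $\operatorname{Sol}_{t-\varepsilon}(M)\to\operatorname{Sol}_t(M)$ is an isomorphism for small $\varepsilon>0$.
2. There is a nonzero polynomial $\Delta\in\mathbb Q[t]$, given by formula (3) in terms of finitely many rational Lagrangian subspaces, with the following property. The map $\operatorname{Sol}_s(M)\to\operatorname{Sol}_t(M)$ is an isomorphism whenever a nondecreasing path in $\{\Delta\neq0\}$ joins $s$ to $t$. Only finitely many isomorphism classes occur among the $\operatorname{Sol}_t(M)$.
3. For large $\lambda$, the maps $\operatorname{Sol}_{-\infty}(M)\to\operatorname{Sol}_{-\lambda}(M)$ and $\operatorname{Sol}_{\lambda}(M)\to\operatorname{Sol}_{+\infty}(M)$ are isomorphisms.

**Theorem B (Riemann–Hilbert embedding).** For all $M,N\in D^b_{\rm hol}(A)$ and $i\in\mathbb Z$, the map
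$$\operatorname{Ext}^i_A(M,N)\longrightarrow\operatorname{Hom}_{D^b(\mathcal P(X))}\big(\operatorname{Sol}N,\operatorname{Sol}M[i]\big)$$
is bijective.

In particular, a holonomic module is determined by its diagram of coherent complexes on $E^n$. Also, $R\Gamma(X,\mathcal O_{+\infty})=\mathcal O(\mathbb T)$ by Cartan's Theorem B. So Theorem A implies that all the spaces $\operatorname{Ext}^i_A(M,\mathcal O(\mathbb T))$ are finite-dimensional.

These results give the constructibility and full faithfulness parts of a higher-dimensional correspondence, as the theorem of D'Agnolo and Kashiwara [DK] does for holonomic $\mathcal D$-modules. I do not determine the essential image, and I do not compare the target with a Fukaya category.

### Method

The starting point is the idea of [Sau]. There, flatness is measured by powers of theta functions, and conjugating by theta functions lets one solve the equation directly, with no Borel–Laplace summation. The Stokes data then become vector bundles on $E$.

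Here we conjugate by the theta weight $|q|^{\varphi_t}$. For $t$ off the walls, in each direction at infinity some equation of the system acquires a single dominant monomial. We glue the resulting approximate inverses into a global one. No formal classification or resolution of singularities is needed.

Section 2 adapts the geometric invariant of Brookes and Groves [BG], the chain homotopies of Bieri and Renz [BR], and the compactness of spaces of orderings [Si]. Recording growth by extra real parameters is in the spirit of [DK].

### Standard facts used

- **(F1)** $A$ is Noetherian, and its finitely generated modules have finite free resolutions [MR, §§7.5, 12.3].
- **(F2)** $A$ is Auslander regular and Cohen–Macaulay, of GK dimension $2n$ [GL, Prop. 4]. Hence, if $N$ is holonomic, so are the right modules $\operatorname{Ext}^i_A(N,A)$.
- **(F3)** (Bernstein's inequality.) Consider a quantum torus in $\kappa$ pairs of variables over a field of characteristic zero, whose parameter is not a root of unity. Its nonzero finitely generated modules have GK dimension at least $\kappa$ [Sab, Cor. 2.1.2; Et, §3.1].
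- **(F4)** (Hörmander's estimate.) Give $\mathbb T$ the flat metric $\sum|dx_i/x_i|^2$, and let $c>0$. On a Stein open subset of $\mathbb T$, every $\bar\partial$-closed $(0,p)$-form $\alpha\in L^2(e^{-c|u|^2})$ with $p\geq1$ equals $\bar\partial\beta$ for some $\beta$ with $\|\beta\|\le C\|\alpha\|$. The constant is independent of $\alpha$ [De, VIII.6].

By (F1), each $M\in D^b_{\rm hol}(A)$ is represented by a bounded complex $P_M$ of finitely generated free modules. Put $Q_M=\operatorname{Hom}_A(P_M,A)$. Then
$$\operatorname{Sol}_t(M)=Q_M\otimes_A\mathcal O_t.$$
We regard the differential $d$ of $Q_M$ as a matrix over $A$. For a matrix $h$ of cohomological degree $-1$, write $[d,h]=dh+hd$.

## 2. Dominant monomials

Put $\Gamma=\mathbb Z^{2n}$ and $U^{(m,j)}=x^my^j$. Then $U^\gamma U^{\gamma'}=q^{\omega(\gamma,\gamma')}U^{\gamma'}U^\gamma$, where $\omega$ is the standard symplectic form. For $\chi\in\mathbb R^{2n}$, let $\deg_\chi a$ be the maximum of $\chi\cdot\gamma$ over the monomials $U^\gamma$ of $a$, with $\deg_\chi0=-\infty$.

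**Lemma 1.** Let $J$ be the annihilator of an element $v$ of a holonomic module.

(a) For all $\chi$ outside a finite union of rational Lagrangian subspaces, $J$ contains an element $1-a$ with $\deg_\chi a<0$.

(b) Let $0\ne\xi\in\mathbb R^n$. There is $m\in\mathbb Z^n$, depending only on $\xi$, with $m\cdot\xi\ne0$ and the following property. The ideal $J$ contains an element $b(x^m)-a$, where $b$ is a nonzero polynomial and $\deg_{(0,\xi)}a<0$.

*Proof.* Let $\preceq$ be a translation-invariant total preorder on $\Gamma$, and let $\Gamma_0=\{\gamma:0\preceq\gamma\preceq0\}$. The quotient $\Gamma/\Gamma_0$ is ordered, hence free, so we can write $\Gamma=\Gamma_0\oplus\Gamma_1$.

Let $A_0$ be the span of the $U^\gamma$ with $\gamma\in\Gamma_0$. Let $J_0$ consist of those $a_0\in A_0$ that are congruent modulo $J$ to a combination of monomials $U^\gamma$ with $\gamma\prec0$. This is a left ideal of $A_0$. Put $N_0=A_0/J_0$.

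If $c_1,\dots,c_p\in A_0$ are linearly independent modulo $J_0$, then the vectors $U^\gamma c_iv$, for $\gamma\in\Gamma_1$, are linearly independent. Indeed, in a nontrivial relation, take the largest $\gamma$ that occurs and multiply on the left by $(U^{\gamma})^{-1}$. This puts a nontrivial combination of the $c_i$ in $J_0$. Counting these vectors gives
$$\operatorname{rk}\Gamma_1+\operatorname{GKdim}N_0\le n\qquad\text{if }N_0\ne0.\tag{1}$$

Let $2\kappa$ be the rank of $\omega|_{\Gamma_0}$. Then $A_0$ contains a quantum torus in $\kappa$ pairs of variables, whose parameter is a positive power of $q$.

(a) If $N_0\neq0$, then (1) and (F3) give $\operatorname{rk}\Gamma_0-\kappa\ge n$. The left side is the maximal rank of an isotropic subgroup of $\Gamma_0$. If $N_0=0$, then $1\in J_0$. So every preorder satisfies a condition of one of two kinds:

- all exponents of $a$ are $\prec0$, for some $1-a\in J$;
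- $\gamma_1,\dots,\gamma_n\in\Gamma_0$, for some independent and pairwise $\omega$-orthogonal $\gamma_1,\dots,\gamma_n$.

Through their sign functions, preorders form a closed subset of the compact space $\{-,0,+\}^\Gamma$. For fixed $a$, or fixed $\gamma_1,\dots,\gamma_n$, the corresponding condition is open. Hence finitely many of these conditions cover all preorders.

Apply this to the preorder defined by $\chi$. A condition of the second kind says that $\chi$ lies in the rational Lagrangian subspace $\{\chi\cdot\gamma_1=\dots=\chi\cdot\gamma_n=0\}$. This proves (a).

(b) Use the preorder defined by $(0,\xi)$. Then $\Gamma_0=\mathbb Z^n\times K$ with $K=\{j\in\mathbb Z^n:j\cdot\xi=0\}$, and $\kappa=\operatorname{rk}K$. By (1), either $N_0=0$ or $\operatorname{GKdim}N_0\le\kappa$.

The rational subspace $K^\perp$ contains $\xi$, so it contains some $m\in\mathbb Z^n$ with $m\cdot\xi\ne0$. The element $x^m$ is central in $A_0$.

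Suppose $J_0\cap\mathbb C[x^m]=0$. Then the class of $1$ in $\mathbb C(x^m)\otimes_{\mathbb C[x^m]}N_0$ is nonzero. By (F3) over the field $\mathbb C(x^m)$, it generates a module of GK dimension at least $\kappa$. Monomials applied to $1$ that are independent over $\mathbb C(x^m)$, multiplied by the powers of $x^m$, form a family independent over $\mathbb C$. Thus $\operatorname{GKdim}N_0\ge\kappa+1$, a contradiction. ∎

**Lemma 2.** Let $M\in D^b_{\rm hol}(A)$.

(a) There is a nonempty finite union $\Lambda$ of rational Lagrangian subspaces such that, for each $\chi\notin\Lambda$, some matrix $h$ over $A$ satisfies
$$\deg_\chi(1-[d,h])<0\quad\text{in every entry}.\tag{2}$$

(b) If $\chi=(0,\xi)\neq0$, then (2) holds for some matrix $h$ over the Ore localization of $A$ at $\mathbb C[x^m]\setminus\{0\}$, where $m\cdot\xi\ne0$.

*Proof.* Apply Lemma 1 to finitely many generators of $H^*(P_M)$. This defines $\Lambda$ and $m$. Let $A'$ be $A$ in case (a), and the localization in case (b). In both cases $A'$ is flat over $A$, and
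$$A'=\bigoplus_{g\in G}R\,U^g$$
with $R$ commutative and Noetherian. In case (a), $R=\mathbb C$ and $G=\Gamma$. In case (b), $R$ is a localization of $\mathbb C[x^{\pm1}]$ and $G=0\times\mathbb Z^n$. The cohomology of $A'\otimes_AP_M$ has finitely many generators, each killed by an element $1-a$ with $\deg_\chi a<0$.

Choose a finite set $\Sigma\subset G$ on which $\chi<0$, which contains the exponents of these elements $a$ and generates the group $G$. Let $G_+$ be the monoid generated by $\Sigma$, and put
$$B=\bigoplus_{g\in G_+}R\,U^g,\qquad \widehat B=\prod_{g\in G_+}R\,U^g.$$
The ring $B$ is a quotient of an iterated skew polynomial ring over $R$, so it is Noetherian.

Grade $B$ by a homomorphism $G\to\mathbb Z$ that is positive on $\Sigma$; one is obtained from a rational approximation of $-\chi$. Then $\widehat B$ is the completion of $B$ for the filtration $(B_{\ge i})$. The Rees ring of this filtration is isomorphic to the Noetherian ring $B[\tau]$. So the Artin–Rees lemma holds, and the usual argument shows that $\widehat B$ is flat as a right $B$-module.

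Let $g_0$ be the sum of the elements of $\Sigma$. Since $A'=\bigcup_iB\,U^{-ig_0}$, the module $\widehat A=\widehat B\otimes_BA'$ is the ring of series supported in some translate of $G_+$. It is flat as a right $A'$-module, and each $1-a$ is invertible in it. Therefore $\widehat A\otimes_AP_M$ is acyclic.

A bounded acyclic complex of free modules is contractible. After dualizing, we get $[d,\widehat h]=1$ for some matrix $\widehat h$ over $\widehat A$. For each constant $C$, only finitely many terms of $\widehat h$ have $\chi$-degree at least $-C$. Let $h$ be their sum. For large $C$, the matrix $1-[d,h]=[d,\widehat h-h]$ has negative degree. ∎

Write each component $L$ of $\Lambda$ as $\{(u,\xi):\alpha_Lu+\beta_L\xi=0\}$, with rational $n\times n$ matrices $\alpha_L,\beta_L$. Define
$$\Delta(t)=\prod_L\ \prod_{\epsilon\in\{+,-\}^n}\det\big(\alpha_L+\beta_L\operatorname{diag}(t_1^{\epsilon_1},\dots,t_n^{\epsilon_n})\big).\tag{3}$$
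Call $t$ *regular* for $M$ if $\Delta(t)\ne0$. The gradient $\nabla\varphi_t(u)$ has coordinates $t_i^{\operatorname{sign}u_i}u_i$. So for regular $t$,
$$(u,\nabla\varphi_t(u))\notin\Lambda\qquad\text{for all }u\ne0.\tag{4}$$

**Lemma 3.** For every $t$, the point $t+\lambda$ is regular for all but finitely many real $\lambda$.

*Proof.* Let $D$ be a real diagonal matrix. If $(u,(D+\lambda)u)$ and $(u',(D+\lambda')u')$ lie in one Lagrangian subspace, then $(\lambda-\lambda')\,u\cdot u'=0$. There are at most $n$ pairwise orthogonal nonzero vectors in $\mathbb R^n$. So each factor of $\Delta(t+\lambda)$ has at most $n$ real zeros. ∎

## 3. A global approximate inverse

Let $\Omega\Subset\mathbb T$ be a small ball on whose closure $\pi$ is injective, and put $V=\pi(\Omega)$. A function on $\pi^{-1}(V)$ is a sequence $f_k(z)=f(q^kz)$, with $k\in\mathbb Z^n$ and $z\in\Omega$. In these terms,
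$$(x^my^jf)_k=z^mq^{m\cdot k}f_{k+j}.$$
We have $u(q^kz)=k+O(1)$, and errors linear in $|k|$ are absorbed by $\varepsilon$. So $\mathcal O_t|_V$ is defined by the local bounds $|f_k|\le C|q|^{\varphi_{t-\varepsilon}(k)}$. The sheaf $\mathcal O_{+\infty}|_V$ consists of all sequences, and $\mathcal O_{-\infty}|_V$ of those that locally have finite support.

A *band operator* is an operator of the form
$$(Tf)_k=\sum_j a_{j,k}f_{k+j},\qquad\|a_{j,k}\|\le C|q|^{C|k|}.$$
Here $j$ runs over a finite set, the $a_{j,k}$ are holomorphic matrices on $\Omega$, and $\|\cdot\|$ is the supremum of the operator norm. Band operators form a ring, which contains the matrices over $A$.

Let $S$ be the unit sphere of $\mathbb R^n$. For $u\in S$, write $k\to u\infty$ if $|k|\to\infty$ and $k/|k|\to u$. For a sequence $a=(a_k)$, put
$$o_u(a)=\limsup_{k\to u\infty}\frac{\log_{|q|}\|a_k\|}{|k|},\qquad
o'_u(a)=\begin{cases}-\infty&\text{if }a_k=0\text{ for all }k\text{ near }u\infty,\\0&\text{otherwise.}\end{cases}$$
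Both quantities are unchanged by a shift of $k$. Define three order functions on band operators:
$$\nu^t_u(T)=\max_j\big(o_u(a_j)+j\cdot\nabla\varphi_t(u)\big),\qquad
\nu^\pm_u(T)=\max_j\big(o'_u(a_j)\pm j\cdot u\big).$$
The first measures the size of $T$ after conjugation by the theta weight. Each of the three satisfies
$$\nu_u(T+T')\le\max(\nu_uT,\nu_uT'),\qquad\nu_u(TT')\le\nu_uT+\nu_uT'.$$
Moreover $\nu_u(T)$ depends only on the coefficients near $u\infty$. As a function of $u$, it is upper semicontinuous and bounded above.

**Proposition 4.** Let $\nu$ be $\nu^+$, $\nu^-$, or $\nu^t$ with $t$ regular for $M$. There is a band operator $h$ such that $T=1-[d,h]$ satisfies $\nu_u(T)\le-1$ for all $u\in S$.

*Proof.* We first find, for each $u$, a band operator $h_u$ with $\nu_u(1-[d,h_u])<0$.

For $\nu^t$, use (4) and Lemma 2(a) with $\chi=(u,\nabla\varphi_t(u))$. This suffices because $\nu^t_u\le\deg_\chi$ on $A$.

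For $\nu^\pm$, use Lemma 2(b) with $\xi=\pm u$. Since $m\cdot u\ne0$, the function $z^mq^{m\cdot k}$ tends uniformly to $0$ or to $\infty$ as $k\to u\infty$. So every nonzero $b(x^m)$ is invertible in the ring of germs of band operators at $u\infty$. The localization in Lemma 2(b) therefore maps to this ring of germs, and $\nu_u^\pm\le\deg_{(0,\pm u)}$ on it. Let $h_u$ represent the germ of the homotopy.

By semicontinuity and compactness, there are an open cover $W_1,\dots,W_p$ of $S$, band operators $h_i$, and $c>0$ such that
$$R_i=1-[d,h_i]\quad\text{satisfies}\quad\nu_u(R_i)\le-c\ \text{ for }u\in\overline{W_i}.$$
Let $\mathbf 1_i$ be multiplication by the indicator function of the cone over $W_i$. For $\ell\geq1$, put
$$g_i=\mathbf 1_ih_i(1+R_i+\dots+R_i^{\ell-1}),\qquad T_i=1-[d,g_i].$$

We have $\nu_u(g_i)\le\nu_u(h_i)$ on $\overline{W_i}$, and $\nu_u(g_i)=-\infty$ elsewhere. Hence $\nu_u(T_i)\le C$ on $S$, with $C$ independent of $\ell$.

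For $u\in W_i$, the operator $T_i$ agrees with $R_i^\ell$ near $u\infty$, because $R_i$ commutes with $d$. So $\nu_u(T_i)\le-\ell c$ there.

The product $T=T_1\cdots T_p$ thus has order at most $(p-1)C-\ell c$ everywhere. This is at most $-1$ for large $\ell$. Finally, the $T_i$ commute with $d$, so
$$1-T=\Big[d,\ \sum_iT_1\cdots T_{i-1}g_i\Big].\qquad∎$$

## 4. Proof of Theorem A

We prove a duality statement at the same time, for use in §5. For $s,t\in\mathbb R^{2n}$, let $\mathcal K_{s,t}$ be the sheaf on $X$ of formal sums $a=\sum_{j\in\mathbb Z^n}a_j(x)y^j$, with $a_j\in\pi_*\mathcal O_{\mathbb T}$, such that locally on $X$
$$|a_j(x)|\le C|q|^{\varphi_{t-\varepsilon}(u(x))-\varphi_{s+\varepsilon}(u(x)+j)}$$
for some $C,\varepsilon>0$ independent of $j$. Over $V$, such a sum is a matrix $a(k,l)(z)=a_{l-k}(q^kz)$, and the condition becomes
$$|a(k,l)|\le C|q|^{\varphi_{t-\varepsilon}(k)-\varphi_{s+\varepsilon}(l)}.$$
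The sheaf $\mathcal K_{s,t}$ is a sheaf of $A$-bimodules, and it contains $A$ if $s\ll t$. Its sections define $\mathcal O_X$-linear maps $\mathcal O_s\to\mathcal O_t$, by absolutely convergent sums.

**Proposition 5.** Let $t$ be regular for $M$. There is an open cube $I$ centered at $t$ such that, for all $s\in I$:

(i) $\operatorname{Sol}_s(M)$ has coherent cohomology;

(ii) $\operatorname{Sol}_s(M)\to\operatorname{Sol}_{s'}(M)$ is an isomorphism if $s\le s'\in I$;

(iii) for every $t'\in\mathbb R^{2n}$, the natural map
$$\operatorname{Hom}_{A^{\rm op}}(Q_M,\mathcal K_{s,t'})\to R\mathcal Hom_{\mathcal O_X}(\operatorname{Sol}_s(M),\mathcal O_{t'})$$
is an isomorphism.

*Proof.* Since $X$ is compact, it suffices to work over one chart $V$. Take $T$ from Proposition 4 for $\nu^t$. By compactness of $S$, its coefficients satisfy
$$\log_{|q|}\|a_{j,k}\|+j\cdot\nabla\varphi_t(k)\le-\tfrac12|k|$$
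for large $|k|$. If $|s-t|_\infty<\delta$, then for each of the finitely many $j$,
$$\varphi_s(k+j)-\varphi_s(k)\le j\cdot\nabla\varphi_t(k)+\delta|j||k|+O(1).$$
So there are a cube $I$ and a radius $k_0$ such that, for $s\in I$,
$$\sum_j\|a_{j,k}\|\,|q|^{\varphi_s(k+j)-\varphi_s(k)}\le\tfrac12\qquad(|k|>k_0).\tag{5}$$

Let $\mathcal R$ be the set of $\mathbb Z^n\times\mathbb Z^n$ matrices $b$ of holomorphic functions on $\Omega$ such that, for all $s'\ll s$ in $I$,
$$\|b(k,l)\|\le C_{s,s'}|q|^{\varphi_s(k)-\varphi_{s'}(l)}.$$
This is a ring. To bound a product, choose $s'\ll s_1\ll s_2\ll s$ and use the convergence of $\sum_k|q|^{\varphi_{s_1}(k)-\varphi_{s_2}(k)}$. The same estimate shows that, for $s\in I$, the ring $\mathcal R$ acts on $\mathcal O_s|_V$ from the left and on $\mathcal K_{s,t'}|_V$ from the right, compatibly with their pairing. It contains the scalar band operators.

Let $e$ be the projection onto the indices $|k|\le k_0$, and let $e_0$ be the projection onto $k=0$. Put $T'=(1-e)T$. By (5),
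$$\|(T')^p(k,l)\|\le2^{-p}|q|^{\varphi_s(k)-\varphi_s(l)}\qquad(s\in I).$$
Hence $1-T'$ is invertible over $\mathcal R$.

Let $\mathcal T$ be the thick subcategory generated by $e_0\mathcal R$ in the bounded homotopy category of right $\mathcal R$-modules. We claim that $Q=Q_M\otimes_A\mathcal R$ belongs to $\mathcal T$.

In each degree $i$, the operator
$$(1-T)(1-T')^{-1}=1-eT(1-T')^{-1}$$
preserves $eQ^i$ and induces the identity on $Q^i/eQ^i$. So the two-term complex $1-T:Q^i\to Q^i$ is homotopy equivalent to a complex $eQ^i\to eQ^i$. It lies in $\mathcal T$, since $eQ^i$ is a finite sum of copies of $e_0\mathcal R$.

The cone of the chain map $1-T:Q\to Q$ is an iterated, termwise split extension of shifts of these two-term complexes. So it also lies in $\mathcal T$. But $1-T=[d,h]$ is null-homotopic, so this cone is $Q\oplus Q[1]$. The claim follows.

Statements (i)–(iii) make sense for any bounded complex of right $\mathcal R$-modules, using the functors $-\otimes_{\mathcal R}\mathcal O_s$ and $\operatorname{Hom}_{\mathcal R}(-,\mathcal K_{s,t'})$. They are preserved by shifts, cones and direct summands. They hold for $e_0\mathcal R$, because
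$$e_0\mathcal O_s=\mathcal O_V,\qquad\mathcal K_{s,t'}e_0=\mathcal O_{t'}.$$
Hence they hold for $Q$. ∎

**Proof of Theorem A(1) and A(2).** Proposition 5(ii) and compactness give the assertion about paths.

For any $t$, Lemma 3 shows that $t-\varepsilon$ is regular for all small $\varepsilon>0$. We have $\mathcal O_t=\varinjlim_{\varepsilon\downarrow0}\mathcal O_{t-\varepsilon}$, and filtered colimits are exact. This gives (1).

Any two points of a cube $I$ have an upper bound in $I$. So the isomorphism class of $\operatorname{Sol}_t(M)$ is locally constant on $\{\Delta\ne0\}$. This semialgebraic set has finitely many components. Together with (1), this completes (2). ∎

**Proof of Theorem A(3).** Work over $V$, and take $T$ from Proposition 4 for $\nu^\pm$. If $a_j$ does not vanish near $u\infty$, then $\pm j\cdot u\le-1$. By compactness, there is $k_0\geq1$ such that
$$a_{j,k}\ne0,\ |k|>k_0\quad\Longrightarrow\quad\pm\big(|k+j|^2-|k|^2\big)\le-|k|.\tag{6}$$
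Since $\|a_{j,k}\|\le C|q|^{C|k|}$, inequality (5) holds with $s=\pm\lambda$ for all large $\lambda$. With $e$ and $T'$ as before, $1-T'$ is therefore bijective on $\mathcal O_{\pm\lambda}$ for all large $\lambda$.

It is also bijective on $\mathcal O_{\pm\infty}$. For the sign $+$, (6) shows that each coordinate of $\sum_p(T')^pf$ is a finite sum. For the sign $-$, it shows that $T'$ is locally nilpotent on finitely supported sequences.

The operator $eT$ takes values in $\mathcal O_{-\infty}$. So $1-T$ agrees with $1-T'$, and is bijective, on the complex
$$Q_M\otimes_A(\mathcal O_{+\infty}/\mathcal O_\lambda),\quad\text{respectively}\quad Q_M\otimes_A(\mathcal O_{-\lambda}/\mathcal O_{-\infty}).$$
It is also null-homotopic. Hence these complexes are acyclic. ∎

Proposition 4 and the last proof apply unchanged when $\Omega$ is replaced by the single point $(1,\dots,1)$. We record the result. Let $A$ act on complex sequences by $(x^my^jc)_k=q^{m\cdot k}c_{k+j}$. Let $\mathrm{Seq}_\lambda$ be the space of sequences with $|c_k|\le C|q|^{-(\lambda+\varepsilon)|k|^2/2}$ for some $C,\varepsilon>0$. Let $\mathrm{Seq}_{\rm fin}$ be the space of finitely supported sequences.

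**Corollary 6.** For $M\in D^b_{\rm hol}(A)$ and large $\lambda$, we have $R\mathrm{Hom}_A(M,\mathrm{Seq}_\lambda/\mathrm{Seq}_{\rm fin})=0$.

## 5. Proof of Theorem B

Fix $M$ and $N$, and put $F=\operatorname{Sol}N$ and $G=\operatorname{Sol}M$. For an $A$-bimodule $B$, or a complex of sheaves of $A$-bimodules, put
$$\Phi(B)=\operatorname{Hom}_{A^{\rm op}}(Q_N,\,Q_M\otimes_AB).$$
This complex has a finite filtration, natural in $B$, whose quotients are finite sums of shifts of $B$. We have $\Phi(A)=R\mathrm{Hom}_A(M,N)$.

We will compute morphisms $F\to G[i]$ by operators that respect all the growth conditions. These operators are series in the monomials of $A$ with very fast Gaussian decay. Step 1 shows that, for holonomic modules, such series can be replaced by finite sums.

An inverse sequence is *pro-zero* if, for each term, the transition map to it from some later term is zero. This property is preserved by subquotients and extensions. Two decreasing families of subobjects are *interleaved* if each member of either family contains a member of the other.

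### Step 1. Algebraicity

Let $A^{(\lambda)}$ be the bimodule of series $\sum_{\gamma\in\mathbb Z^{2n}}c_\gamma U^\gamma$ with $|c_\gamma|\le C|q|^{-(\lambda+\varepsilon)|\gamma|^2/2}$ for some $C,\varepsilon>0$. We claim that
$$\Phi(A^{(\lambda)}/A)\ \text{ is acyclic for large }\lambda.\tag{7}$$

Let $X_1,\dots,X_{2n},Y_1,\dots,Y_{2n}$ be the generators of $A_{2n}$, acting on the sequences $(c_\gamma)$ as in Corollary 6. Left multiplication by $x_i$ and $y_i$ acts as $Y_i^{-1}$ and $X_iY_{n+i}^{-1}$. Right multiplication by $x_i$ and $y_i$ acts as $X_{n+i}Y_i^{-1}$ and $Y_{n+i}^{-1}$.

The exponents of these monomials form a basis of $\mathbb Z^{4n}$. We thus obtain an isomorphism $A\otimes A^{\rm op}\simeq A_{2n}$, which identifies $A^{(\lambda)}/A$ with $\mathrm{Seq}_\lambda/\mathrm{Seq}_{\rm fin}$.

Now $\Phi(B)=\operatorname{Hom}_{A\otimes A^{\rm op}}(P_M\otimes_{\mathbb C}Q_N,B)$. By (F2) and the Künneth formula, the complex $P_M\otimes_{\mathbb C}Q_N$ has holonomic cohomology over $A_{2n}$. So Corollary 6 gives (7).

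### Step 2. Resolution by finite grids

By Lemma 3, the points that are not regular for $N$ form a set of measure zero. Choose $o\in[-1,1]^{2n}$ such that every point of $o+\mathbb Q^{2n}$ is regular for $N$.

For $r\ge1$, put $\eta_r=4^{-r}$. Let $Z_r$ be the box $o+[-r,r]^{2n}$, subdivided into cubes of side $\eta_r$. A cell $\sigma$ of $Z_r$, of any dimension, has a smallest vertex $\sigma^-$ and a largest vertex $\sigma^+$. Put
$$s(\sigma)=\sigma^--\eta_r,\qquad t(\sigma)=\sigma^++\eta_r.$$
If $\sigma'$ is a face of $\sigma$, or a cell of $Z_{r+1}$ contained in $\sigma$, then
$$s(\sigma)\le s(\sigma')\ll t(\sigma')\le t(\sigma).\tag{8}$$

For an $\mathcal O_X$-module $\mathcal E$ and $p\in\mathbb R^{2n}$, let $\mathcal E\langle p\rangle\in\mathcal P(X)$ be equal to $\mathcal E$ at parameters $t\ge p$, and zero elsewhere. The functor $\mathcal E\mapsto\mathcal E\langle p\rangle$ is exact, and it is left adjoint to evaluation at $p$.

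By (8), the objects $F_{s(\sigma)}\langle t(\sigma)\rangle$ form a cellular chain complex on $Z_r$. Let $B_r$ be its total complex. Subdivision gives chain maps $B_r\to B_{r+1}$. The transition maps of $F$, applied on the vertices, give compatible augmentations $B_r\to F$.

We claim that $\varinjlim B_r\to F$ is a quasi-isomorphism. Fix $t$. For large $r$, the cells with $t(\sigma)\le t$ form a nonempty box. Let $p_r$ be its largest vertex.

For any diagram $\mathcal E_0\to\dots\to\mathcal E_a$, the cellular sequence
$$0\to\bigoplus_{i<a}\mathcal E_i\to\bigoplus_{i\le a}\mathcal E_i\to\mathcal E_a\to0$$
is exact. Applying this in each coordinate gives $(B_r)_t\simeq F_{p_r-\eta_r}$. The points $p_r-\eta_r$ increase to $t$, and $F_t=\varinjlim_{s\ll t}F_s$. This proves the claim.

Thus $F$ is the homotopy colimit of the $B_r$, and we have Milnor's exact sequence
$$0\to{\varprojlim_r}^1\operatorname{Hom}(B_r,G[i-1])\to\operatorname{Hom}(F,G[i])\to\varprojlim_r\operatorname{Hom}(B_r,G[i])\to0.\tag{9}$$

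### Step 3. Passage to kernels

Let $\mathcal C_r$ be the cellular cochain complex of sheaves of bimodules
$$\mathcal C_r^{\,a}=\bigoplus_{\sigma\subset Z_r,\ \dim\sigma=a}\mathcal K_{s(\sigma),t(\sigma)}.$$
Its differential is well defined by (8). Summing over subdivisions gives maps $\mathcal C_{r+1}\to\mathcal C_r$. Constant $0$-cochains give compatible maps $A\to\mathcal C_r$.

Choose an injective resolution $G\to\mathcal I$ in $\mathcal P(X)$. Evaluation has an exact left adjoint, so each $G_t\to\mathcal I_t$ is an injective resolution. Since $s(\sigma)$ is regular for $N$, the chain map
$$\Phi(\mathcal K_{s(\sigma),t(\sigma)})\to\mathcal Hom_{\mathcal O_X}(F_{s(\sigma)},\mathcal I_{t(\sigma)})$$
is a quasi-isomorphism. This follows from Proposition 5(iii) for $N$, after filtering $Q_M$ by degree.

These chain maps commute with the face and subdivision maps. Their targets are complexes of flabby sheaves. Summing over the cells and using the adjunction, we obtain isomorphisms
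$$\operatorname{Hom}(B_r,G[i])\simeq\mathbb H^i(X,\Phi(\mathcal C_r)),\tag{10}$$
compatible with $r$. Under (10), the composite
$$\operatorname{Ext}^i_A(M,N)\xrightarrow{\ \operatorname{Sol}\ }\operatorname{Hom}(F,G[i])\to\operatorname{Hom}(B_r,G[i])\tag{11}$$
is the map induced by $A\to\mathcal C_r$.

### Step 4. The higher cohomology sheaves are pro-zero

We show that $\mathcal H^a(\mathcal C_{r+1})\to\mathcal H^a(\mathcal C_r)$ is zero for $a>0$.

Work at a stalk, and write kernels as matrices. For each position $(k,l)$, put
$$v=\rho(k)-\rho(l),\qquad w=\tfrac12(|k|^2+|l|^2),\qquad\mu(\sigma)=\max_{p\in\sigma}\,p\cdot v.$$
For a cell $\sigma$ of $Z_r$, the definitions give
$$\mu(\sigma)+\eta_rw\ \le\ \varphi_{t(\sigma)}(k)-\varphi_{s(\sigma)}(l)\ \le\ \mu(\sigma)+2\eta_rw.\tag{12}$$
Let $c\in\mathcal C_r^{\,a}$ be the image of a cocycle of $\mathcal C_{r+1}$. Since $2\eta_{r+1}=\eta_r/2$, the upper bound in (12) gives
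$$|c(\sigma)(k,l)|\le C|q|^{\mu(\sigma)+\eta_rw/2}.\tag{13}$$

Each corner $b$ of $Z_r$ defines a contraction $H_b$ of the cellular chain complex of $Z_r$, as follows. In one coordinate, let $\Pi$ send every vertex to $b$, let $H$ send a vertex to the path from $b$ to that vertex, and let both maps kill edges. On the product, put
$$H_b=\sum_i\Pi^{\otimes(i-1)}\otimes H\otimes1^{\otimes(2n-i)}.$$
Then $\partial H_b+H_b\partial=1$ in positive degrees.

For each $(k,l)$, choose a corner $b=b(k,l)$ at which $p\cdot v$ is minimal. Moving any coordinate towards $b$ does not increase $p\cdot v$. So every cell $\sigma$ occurring in $H_b\tau$ has $\mu(\sigma)\le\mu(\tau)$.

Define an $(a-1)$-cochain by
$$c'(\tau)(k,l)=c(H_{b(k,l)}\tau)(k,l).$$
Its coboundary is $c$. The number of terms in $H_b\tau$ is bounded independently of $(k,l)$, so $c'$ also satisfies (13). By the lower bound in (12), $c'$ belongs to $\mathcal C_r^{\,a-1}$, with $\varepsilon=\eta_r/2$. This proves the assertion.

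### Step 5. The zeroth cohomology sheaf

Put $\mathcal Z_r=\mathcal H^0(\mathcal C_r)$. It is the intersection of the sheaves $\mathcal K_{p-\eta_r,\,p+\eta_r}$ over the vertices $p$ of $Z_r$.

Define $v$ and $w$ as in Step 4, with $(k,l)$ replaced by $(u,u+j)$, where $u=u(x)$. Then $\mathcal Z_r$ is defined by the local bounds
$$|a_j(x)|\le C|q|^{\,o\cdot v-r|v|_1+(\eta_r-\varepsilon)w}\quad\text{for some }C,\varepsilon>0.\tag{14}$$
We have $|o\cdot v|\le|v|_1$ and $|v|_1=\sum_i\big|\int_{u_i}^{u_i+j_i}|s|\,ds\big|$. Therefore
$$\tfrac14|j|^2\le|v|_1\le|j||u|+\tfrac12|j|^2,\qquad\tfrac12|u|^2\le w\le\tfrac32|u|^2+|j|^2.$$
So the exponent in (14) is at most
$$-\tfrac{r-1}4|j|^2+\eta_r\big(\tfrac32|u|^2+|j|^2\big).$$
For $\varepsilon=\eta_r/2$, it is at least
$$-(r+1)\big(|j||u|+\tfrac12|j|^2\big)+\tfrac{\eta_r}4|u|^2.$$
It follows that the $\mathcal Z_r$ are interleaved with the sheaves $\mathcal G_\lambda$, $\lambda\to\infty$, defined by the local bounds
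$$|a_j(x)|\le C|q|^{|u|^2/\lambda-\lambda|j|^2}.$$
We draw two conclusions.

**(a) The bimodules $\Gamma(X,\mathcal Z_r)$ are interleaved with the $A^{(\lambda)}$.**

For a global section of $\mathcal G_\lambda$, the bound holds on all of $\mathbb T$, since $X$ is compact. Write $a_j=\sum_mc_{m,j}x^m$. Cauchy's estimate on the torus $u=\lambda m/2$ gives
$$|c_{m,j}|\le C|q|^{-\lambda|m|^2/4-\lambda|j|^2}.$$
Conversely, coefficients bounded by $C|q|^{-\lambda(|m|^2+|j|^2)}$ define a section of $\mathcal G_\lambda$, because $m\cdot u\le|u|^2/(2\lambda)+\lambda|m|^2/2$.

**(b) For $i>0$, the sequence $H^i(X,\mathcal Z_r)$ is pro-zero.**

Let $\mathcal L_\lambda$ be the sheaf of holomorphic families $(a_j)$ such that
$$\sum_j|q|^{2\lambda|j|^2}\int_{\pi^{-1}(K)}|a_j|^2\,|q|^{-2|u|^2/\lambda}<\infty$$
for every compact subset $K$ of the domain. The integral uses the flat volume form.

Direct integration gives $\mathcal G_{2\lambda}\subset\mathcal L_\lambda$. The mean value inequality gives $\mathcal L_{2\lambda}\subset\mathcal G_\lambda$. So it suffices to show that $H^i(X,\mathcal L_\lambda)=0$ for $i>0$.

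Consider the sheaves of families $(\alpha_j)$ of $(0,p)$-forms such that both $(\alpha_j)$ and $(\bar\partial\alpha_j)$ satisfy the same integrability condition. They are modules over $C^\infty_X$, hence fine.

Apply (F4) to each $\alpha_j$; the constant does not depend on $j$. On preimages of small balls, this shows that these sheaves resolve $\mathcal L_\lambda$. On $\mathbb T$, it shows that their complex of global sections is exact in positive degrees. This proves (b).

### Step 6. Conclusion

Compute $R\Gamma$ by Godement resolutions, which are functorial and preserve the bimodule structures. Consider the maps
$$A\longrightarrow\Gamma(X,\mathcal Z_r)\longrightarrow R\Gamma(X,\mathcal C_r).$$

By Steps 4 and 5(b), the terms $H^i(X,\mathcal H^a(\mathcal C_r))$ of the hypercohomology spectral sequence are pro-zero for $(i,a)\neq(0,0)$. So the cone of the second map has pro-zero cohomology. This remains true after applying $\Phi$, by the finite filtration of $\Phi$.

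By Step 5(a), for each $r$ and each large $\lambda$, some transition map into $\Gamma(X,\mathcal Z_r)/A$ factors through $A^{(\lambda)}/A$. By (7), the complexes $\Phi(\Gamma(X,\mathcal Z_r)/A)$ therefore have pro-zero cohomology.

Together with (10), this shows that the maps (11) have pro-zero kernels and cokernels. Hence, for every $i$,
$$\operatorname{Ext}^i_A(M,N)\xrightarrow{\ \sim\ }\varprojlim_r\operatorname{Hom}(B_r,G[i]),\qquad{\varprojlim_r}^1\operatorname{Hom}(B_r,G[i])=0.$$
By (9), the map $\operatorname{Ext}^i_A(M,N)\to\operatorname{Hom}(F,G[i])$ induced by $\operatorname{Sol}$ is bijective. This proves Theorem B. ∎
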